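\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{D}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\bT}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tI}{\mathrm{I}}
\newcommand{\tII}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}

\title[Quasisymmetric parametrization of chord-arc spaces]{Quasisymmetric parametrization of chord-arc spaces with small constant}
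\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete metric space is quasisymmetrically equivalent to $\R^n$ if each of its balls is Gromov-Hausdorff close to a Euclidean ball and has at most slightly larger Hausdorff measure. In particular, the chord-arc surfaces with small constant introduced by Semmes admit quasisymmetric parametrizations in every dimension and codimension. This was known only in dimensions one and two. These surfaces are moreover images of planes under ambient quasiconformal maps with dilatation close to one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper deals with the parametrization of chord-arc surfaces with small constant. Semmes introduced these surfaces in 1991 \cite{Sem1,Sem2} as the higher dimensional version of almost straight chord-arc curves. His work left open whether they admit quasisymmetric parametrizations in dimension three and higher. We prove that they do, and that neither smoothness nor an ambient space is needed.

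Fix an integer $n\ge2$. Let $\bB_r$ be the open ball of radius $r$ about $0\in\R^n$, let $\omega_n$ be the volume of $\bB_1$, and let $\cH^n$ be the Hausdorff measure, normalized to agree with the Lebesgue measure on $\R^n$. We call \emph{$\delta$-chord-arc space} a non-empty complete metric space $(X,\dist)$ such that, for all $x\in X$ and $r>0$,
\begin{equation}\label{eq:R}\tag{R}
\dist_{GH}(B_r(x),\bB_r)\le\delta r
\end{equation}
and
\begin{equation}\label{eq:V}\tag{V}
\cH^n(B_r(x))\le(1+\delta)\,\omega_nr^n .
\end{equation}
Given a homeomorphism $H$ of $[0,\infty)$, an injective map $f$ between metric spaces is \emph{$H$-quasisymmetric} if
\[
\frac{\dist(f(x),f(y))}{\dist(f(x),f(z))}\le H\left(\frac{\dist(x,y)}{\dist(x,z)}\right)\qquad\text{whenever }x\ne z.
\]
Similarities correspond to $H(\lambda)=\lambda$. For $\eps\in(0,1)$ we set
\[
H_\eps(\lambda):=(1+\eps)\max\{\lambda^{1+\eps},\lambda^{1-\eps}\}.
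\]

Our first result upgrades the intrinsic Reifenberg theorem of Cheeger and Colding \cite[Appendix 1]{CC}, which provides bi-H\"older charts under \eqref{eq:R} alone.

\begin{theorem}\label{th:main}
For any $\eps\in(0,1)$ there is $\delta=\delta(n,\eps)>0$ such that every $\delta$-chord-arc space $X$ admits an $H_\eps$-quasisymmetric homeomorphism $f:\R^n\to X$.
\end{theorem}

Assumption \eqref{eq:V} cannot be dropped. The product of a flat snowflake curve with a line satisfies \eqref{eq:R} and has no quasisymmetric parametrization, see \cite{Vai} and \cite[Section 1]{DT}. For two-dimensional spheres, Bonk and Kleiner \cite{BK} showed that Ahlfors regularity and linear local contractibility are sufficient, but this fails in dimension three \cite{Sem3}.

Consider now a closed non-empty set $\Sigma\subset\R^N$, $N>n$. Assume that for all $x\in\Sigma$ and $r>0$ there is an affine $n$-plane $P$ through $x$ such that
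\begin{equation}\label{eq:CA}\tag{CA}
\dist_H\big(\Sigma\cap B_r(x),P\cap B_r(x)\big)\le\delta r,\qquad
\cH^n(\Sigma\cap B_r(x))\le(1+\delta)\,\omega_nr^n,
\end{equation}
where $\dist_H$ is the Hausdorff distance. Chord-arc surfaces with small constant satisfy \eqref{eq:CA}, with $\delta$ tending to zero with the constant. We refer to \cite{Sem1} for hypersurfaces, to \cite{Bla} for higher codimension, and to \cite[Section 1]{BZ} for the non-smooth formulation.

Our second result answers the question above. For $n=2$, Semmes \cite{Sem2} obtained a quasisymmetric parametrization from the uniformization theorem; see \cite{BZ} for varifolds. For $n\ge3$, the best parametrizations known to us are bi-H\"older with $L^p$ bounds on the derivative \cite{Sem2,BZ}. The bi-Lipschitz theorem of David and Toro \cite{DT} requires in addition a uniform bound on the square sums of the Jones numbers.

\begin{theorem}\label{th:surfaces}
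For any $\eps\in(0,1)$ there is $\delta=\delta(N,\eps)>0$ such that, if $\Sigma\subset\R^N$ satisfies \eqref{eq:CA}, then there is an $H_\eps$-quasisymmetric homeomorphism $f:\R^n\to\Sigma$ which extends to a $(1+\eps)$-quasiconformal homeomorphism of $\R^N$.
\end{theorem}

The proofs build on the method by which Carron, Mondello and Tewodrose \cite{CMT} treat limits of manifolds with a Kato bound on the Ricci curvature. There, every almost Euclidean ball carries a harmonic splitting map $u$. The splitting property propagates to all smaller balls outside a set of small measure \cite[Section 3.3]{CMT}, as in \cite{BPS}. On the remaining balls a Transformation Theorem \cite[Section 5.4]{CMT}, going back to \cite{CN,CJN}, provides matrices $T_s$ such that $T_s\circ u$ is a splitting at scale $s$. These matrices may degenerate like a small power of $s$, and the resulting charts are bi-H\"older.

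We have no curvature assumption, hence no Bochner formula. We show in Section \ref{sec:split} that \eqref{eq:V} alone yields splitting maps with the propagation property. We then use the small measure of the exceptional set to alter the map there, so that the transformation matrices can be taken scalar. Say that $u$ is an \emph{$\eta$-isometry on $B_r(x)$} if
\[
\big||u(y)-u(z)|-\dist(y,z)\big|\le\eta r\qquad\text{for all }y,z\in B_r(x).
\]

\begin{theorem}[Conformal Transformation Theorem]\label{th:transf}
For any $\eta>0$ there is $\delta=\delta(n,\eta)>0$ such that every $\delta$-chord-arc space $X$ admits a map $F:X\to\R^n$ with the following property. For all $x\in X$ and $r>0$ there is a number $\alpha(x,r)>0$ such that $\alpha(x,r)^{-1}F$ is an $\eta$-isometry on $B_r(x)$.
\end{theorem}

To prove this, we measure the distortion of a matrix by a quartic functional $Q$. At each generation of exceptional balls we decrease $Q$ by more than the gluing errors increase it. Where the matrix $\nabla Q$ is invertible, it is enough to have a Lipschitz vector field with positive divergence on the exceptional set. We obtain it by dualizing the argument of De Philippis and Rindler \cite{DPR}, whose theorem enters the proof of rectifiability in \cite{CMT}. For $n\ge3$ the matrix $\nabla Q$ can be singular. At such points $Q$ turns out to be strictly concave along a rank-one line, a phenomenon found by Iwaniec \cite{Iwa} for the linear dilatation. A corrugation in the manner of Nash and Kuiper \cite{Nash,Kui} then decreases $Q$.

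The use of successive generations of exceptional balls is already present in \cite{Sem2}. A different correction of degenerating coordinates was recently used in \cite{OAI} to get bi-Lipschitz charts at regular points of non-collapsed RCD spaces. It relies on positivity and summability properties coming from the Ricci bound, which are not available here. We do not address bi-Lipschitz parametrizations.

\section{Preliminaries}

From now on $X$ is a $\delta$-chord-arc space and $\delta$ is small. Balls are open and come with a center and a radius. If $B=B_r(x)$, then $\lambda B:=B_{\lambda r}(x)$, and $\bB_r(z):=z+\bB_r$. We write $|E|$ for the outer Lebesgue measure of $E\subset\R^n$, $\|A\|$ for the operator norm, and $b\otimes\xi$ for the matrix $b\,{}^t\xi$. Rigid motions may reverse the orientation.

The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $n$ and, once it is introduced, on the parameter $q$. We denote by $\Psi(\eps)$ any positive quantity depending only on $n,\delta,\eps$ which tends to $0$ as $(\delta,\eps)\to0$. We write $\Psi$ if it depends only on $n$ and $\delta$.

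\subsection{Almost isometries}
By \eqref{eq:R}, each ball $B_r(x)$ admits a $3\delta$-isometry $\phi$ into $\bB_r$ with $3\delta r$-dense image. All points of $B_r(x)$ are within $r$ of $x$, so $|\phi(x)|\le6\delta r$. After a translation, $\phi(x)=0$ and every point of $\bB_r$ lies within $C\delta r$ of the image. We call such a map a \emph{chart} of $B_r(x)$. It need not be continuous.

\begin{lemma}\label{lem:rigid}
Let $\eps\le1$, and let $u,u'$ be $\eps$-isometries on $B_r(x)$ vanishing at $x$. Then there is $O\in\mathrm O(n)$ such that $|u'-Ou|\le C(\eps+\delta)r$ on $B_r(x)$. Moreover, every point of $\bB_r$ lies within $C(\eps+\delta)r$ of $u(B_r(x))$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that $h:=\eps+\delta$ is small. It suffices to compare $u$ with a chart $\phi$. By polarization,
\[
\langle u(y),u(z)\rangle=\langle\phi(y),\phi(z)\rangle+O(h).
\]
Pick $z_i$ with $\phi(z_i)=e_i+O(h)$. Then $u(z_i)=Oe_i+O(h)$ for some $O\in\mathrm O(n)$, and the choice $z=z_i$ gives $u=O\phi+O(h)$.
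\end{proof}

The next lemma is a weak form of Reifenberg's theorem. A direct proof is given in the Appendix.

\begin{lemma}\label{lem:onto}
If $u$ is a continuous $\eps$-isometry on $B_r(x)$, then $u(B_r(x))$ contains the ball of center $u(x)$ and radius $(1-C(\eps+\delta))r$.
\end{lemma}

\subsection{A measure of distortion}
For a non-zero $n\times n$ matrix $A$, set
\[
Q(A):=\min_{s\ge0}\ \tr\big[(s\,{}^t\!AA-\Id)^4\big].
\]
The function $Q$ is invariant under dilations, and under left and right multiplication by $\mathrm O(n)$. It is Lipschitz on $\{1/2\le\|A\|\le2\}$, because the minimizing $s$ stays bounded there. If $Q(A)\le q<1$, there is $\alpha>0$ such that
\begin{equation}\label{eq:sv}
\text{all singular values of $\alpha^{-1}A$ lie in }[1-q^{1/4},1+q^{1/4}].
\end{equation}
If $A$ is invertible and $Q(A)>0$, the function of $s$ being minimized has positive second derivative, and its derivative at $0$ is negative. By the implicit function theorem, $Q$ is smooth near such a matrix.

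\section{Splitting maps and consequences of the volume bound}\label{sec:split}

In this section we introduce a substitute for harmonic splitting maps and prove that it has the propagation property.

\subsection{Splitting maps}
Let $\cL(X)$ be the set of finite convex combinations of maps $R\circ w$, where $R$ is a rigid motion of $\R^n$ and $w:X\to\R^n$ has $1$-Lipschitz components. This set is convex and invariant under rigid motions. Its elements are $\sqrt n$-Lipschitz.

\begin{D}
An \emph{$\eps$-splitting} of a ball $B$ is a map $u\in\cL(X)$ which is an $\eps$-isometry on $B$.
\end{D}

Let $\phi$ be a chart of $B=B_r(x)$. The functions $y\mapsto\inf_{z\in B}(\phi_i(z)+\dist(y,z))$ are $1$-Lipschitz on $X$ and lie within $3\delta r$ of $\phi_i$ on $B$. Hence we can fix, once and for all,
\[
\text{a $C\delta$-splitting $u_{x,r}$ of $B_r(x)$ with $u_{x,r}(x)=0$.}
\]

The following lemma is an approximate form of the argument behind Besicovitch's volume inequality and its equality case.

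\begin{lemma}\label{lem:vol}
Let $u\in\cL(X)$.
\begin{enumerate}[i)]
\item For any Borel set $E\subset X$, we have $|u(E)|\le(1+\Psi)\cH^n(E)$.
\item If $|u(B_r(x))|\ge(1-\eps)\omega_nr^n$, then $u$ is a $\Psi(\eps)$-splitting of $B_r(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cN$ be the set of Lipschitz maps $\bar u:\R^n\to\R^n$ such that the sum of the singular values of $d\bar u$ is at most $n$ almost everywhere. This sum is a norm. Hence $\cN$ is convex and, modulo constants, compact for locally uniform convergence. It contains $\cL(\R^n)$, since a matrix with rows of length at most $1$ is a sum of $n$ rank-one matrices of norm at most $1$.

For $\bar u\in\cN$, the arithmetic-geometric inequality gives $|\det d\bar u|\le1$, with equality only where $d\bar u\in\mathrm O(n)$. Thus $|\bar u(K)|\le|K|$ for compact $K$. Suppose that equality holds for $K=\overline{\bB}_1$. Then $d\bar u\in\mathrm O(n)$ almost everywhere in $K$, so $\bar u$ is $1$-Lipschitz on $K$. The set $\bar u(K)$ is a compact subset of $\bar u(0)+K$ with full measure, hence equals $\bar u(0)+K$. A $1$-Lipschitz map of a compact metric space onto itself is an isometry, so $\bar u$ is an isometry on $K$.

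Now let $\phi$ be a chart of $B=B_r(x)$. If $h$ is $1$-Lipschitz on $X$, then $\bar h(z):=\inf_{y\in B}(h(y)+|z-\phi(y)|)$ is $1$-Lipschitz on $\R^n$, and $|h-\bar h\circ\phi|\le3\delta r$ on $B$. Therefore there is $\bar u\in\cN$ such that
\begin{equation}\label{eq:transfer}
|u-\bar u\circ\phi|\le C\delta r\quad\text{on }B.
\end{equation}

For i), it suffices to show that $|u(E)|\le(1+\Psi)\omega_n(\diam E/2)^n$ for every bounded set $E$. Consider spaces with $\delta_k\to0$, maps $u_k$, and sets $E_k$ rescaled to have diameter $1$. Apply \eqref{eq:transfer} on a ball of radius $2$ centered in $E_k$. After subtracting constants and extracting, $\bar u_k\to\bar u\in\cN$, and the closures of $\phi_k(E_k)$ converge to a compact set $K$ of diameter at most $1$. Any neighborhood of $\bar u(K)$ contains $u_k(E_k)$ for large $k$. By the isodiametric inequality,
\[
\limsup_k|u_k(E_k)|\le|\bar u(K)|\le|K|\le\omega_n2^{-n}.
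\]

For ii), argue in the same way with unit balls and $\delta_k,\eps_k\to0$. The limit map satisfies $|\bar u(\overline\bB_1)|\ge\omega_n$, so it is an isometry on $\overline\bB_1$. By \eqref{eq:transfer}, the maps $u_k$ are $o(1)$-isometries.
\end{proof}

Applying Lemmas \ref{lem:onto} and \ref{lem:vol} to $u_{x,r}$, we get the lower bound
\begin{equation}\label{eq:lower}
\cH^n(B_r(x))\ge(1-\Psi)\,\omega_nr^n.
\end{equation}

\subsection{Propagation of splittings}

\begin{prop}\label{prop:propagation}
There is $\zeta=\Psi(\eps)$ with the following property. Let $u$ be an $\eps$-splitting of $B=B_r(x)$. Let $B_{s_i}(y_i)\subset B$ be pairwise disjoint balls, none of which has $u$ as a $\zeta$-splitting. Then $\sum_is_i^n\le\zeta r^n$.
\end{prop}

\begin{proof}
We may assume that the family is finite and that $\eps$ is small. By \eqref{eq:V}, \eqref{eq:lower} and Lemmas \ref{lem:onto} and \ref{lem:vol}, there is $\kappa=\Psi(\eps)\le1/2$ such that
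\[
|u(B)|\ge(1-\kappa)\omega_nr^n,\qquad|u(E)|\le(1+\kappa)\cH^n(E),\qquad\Big|\frac{\cH^n(B_s(y))}{\omega_ns^n}-1\Big|\le\kappa
\]
for all Borel sets $E$ and all balls $B_s(y)$. By Lemma \ref{lem:vol} ii), we can choose $\zeta=\Psi(\eps)$, $\zeta\ge8\sqrt\kappa$, so that each ball $B_i$ of the family satisfies $|u(B_i)|\le(1-\sqrt\kappa)\omega_ns_i^n$. Set $S=\sum s_i^n$. From $|u(B)|\le|u(B\setminus\bigcup B_i)|+\sum|u(B_i)|$ we obtain
\[
(1-\kappa)r^n\le(1+\kappa)\big[(1+\kappa)r^n-(1-\kappa)S\big]+(1-\sqrt\kappa)S.
\]
Hence $(\sqrt\kappa-\kappa^2)S\le4\kappa r^n$, and $S\le8\sqrt\kappa\,r^n$.
\end{proof}

\section{Decreasing the distortion in Euclidean space}

This section contains the two Euclidean results which will allow us to decrease $Q$.

\subsection{Prescribing the divergence on a small set}
The next proposition is close to the Lusin type theorem of De Masi and Marchese for singular measures \cite{DM}. We need a version with no exceptional set and with constants uniform over all sets of small measure. The combination of a weak $L^1$ estimate with compactness in Step 1 comes from \cite{DPR}.

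\begin{prop}\label{prop:div}
For any $\sigma>0$ there are $\Lambda,\mu>0$, depending only on $n$ and $\sigma$, with the following property. For every open set $U\subset\bB_{1/2}$ with $|U|\le\mu$, there is a $\Lambda$-Lipschitz map $v:\R^n\to\R^n$, smooth in $U$, such that $|v|\le\sigma$ on $\R^n$ and
\[
\Div v\ge1,\qquad|\nabla^2v|\le\frac{\Lambda}{\operatorname{dist}(\cdot,\R^n\setminus U)}\qquad\text{in }U.
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $\mathcal V_k$ be the set of Lipschitz vector fields on $\bT=\R^n/\mathbb Z^n$ with $|v|\le\sigma/2$ and $|\nabla v|\le k$. We claim that for some $k=k(n,\sigma)$, every measurable $U\subset\bT$ with $|U|\le1/k$ admits $v\in\mathcal V_k$ with $\Div v\ge1$ almost everywhere on $U$.

Suppose that for each $k$ there is a counterexample $U_k$. The set $\{\Div v:v\in\mathcal V_k\}$ is convex and weakly compact in $L^2(\bT)$. It is disjoint from the closed convex set $\{h:h\ge1\text{ a.e.\ on }U_k\}$, so some $p_k\in L^2(\bT)$ separates the two sets strictly. As $\int p_kh$ is bounded below on the second set, $p_k$ is non-negative and vanishes outside $U_k$. Normalize it by $\int p_k=1$. Then $\int p_k\Div v\le1$ on $\mathcal V_k$, that is,
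\[
\Big|\int p_k\Div v\Big|\le\max\Big\{\frac2\sigma\|v\|_\infty,\frac1k\|\nabla v\|_\infty\Big\}\qquad\text{for all smooth }v.
\]
The Hahn-Banach and Riesz theorems give a vector measure $f_k$ of mass at most $2/\sigma$ and a matrix measure $S_k$ of mass at most $1/k$ such that
\[
\nabla p_k=f_k+\Div S_k .
\]
Mollify this identity at a scale so small that $p_k$ changes by at most $1/k$ in $L^1$, and keep the same notation. Now all terms are smooth, the mass bounds persist, $\int p_k=1$, and $p_k\to0$ in measure. Moreover,
\[
p_k-1=\Delta^{-1}\Div f_k+\Delta^{-1}\Div\Div S_k .
\]
The operator $\Delta^{-1}\Div\Div$ is a Calder\'on-Zygmund operator, hence of weak type $(1,1)$. So the last term tends to $0$ in measure. The operator $\Delta^{-1}\Div$ is a convolution with an integrable kernel on $\bT$, hence is compact on $L^1$. A subsequence of $\Delta^{-1}\Div f_k$ therefore converges in $L^1$, and its limit must be $-1$. This is impossible because these functions have mean zero.

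\textbf{Step 2.} Take $\mu=1/k$, view $U$ as a subset of $\bT$, and let $v_0$ be the periodic field given by Step 1. Let $d$ be a regularized distance to $\R^n\setminus U$ \cite[Chapter VI]{Stein}. Thus $d$ is comparable to this distance and not larger than it, and in $U$ it is smooth with $|\nabla d|\le C$ and $|\nabla^2d|\le C/d$. With a smooth probability density $\varpi$ supported in $\bB_1$ and $\beta\in(0,1/2)$, set
\[
v(z):=2\int v_0\big(z+\beta d(z)y\big)\varpi(y)\,dy .
\]
Then $|v|\le\sigma$ and $v$ is $Ck$-Lipschitz. In $U$ we have $\Div v\ge2(1-C\beta k)$, which is at least $1$ for a suitable $\beta=\beta(n,k)$. For $z,z_0\in U$ we can also write
\[
v(z)=2v_0(z_0)+2\int\big(v_0(y)-v_0(z_0)\big)(\beta d(z))^{-n}\varpi\Big(\frac{y-z}{\beta d(z)}\Big)dy .
\]
So $v$ is smooth in $U$, and differentiating twice at $z=z_0$ gives the bound on $\nabla^2v$.
\end{proof}

\subsection{Rank-one directions}
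Fix $q\in(0,1/16)$ and consider the compact set
\[
\cK:=\{A:\|A\|=1,\ q/2\le Q(A)\le q\}.
\]
The function $Q$ is smooth on a neighborhood of $\cK$. Its gradient is defined by $DQ(A)[E]=\tr({}^t\nabla Q(A)\,E)$.

\begin{prop}\label{prop:alg}
Every $A\in\cK$ satisfies at least one of the following.
\begin{enumerate}
\item[\normalfont(I)] There is a matrix $Y$ with $\|Y\|\le C$ such that $DQ(A)[YE]=-\tr E$ for all matrices $E$.
\item[\normalfont(II)] There are $\xi,b,c\in\R^n$ with $|\xi|=1$ and $|b|,|c|\le C$ such that
\[
DQ(A)[b\otimes\xi]=0,\qquad D^2Q(A)[b\otimes\xi,b\otimes\xi]=-4,\qquad DQ(A)[c\otimes\xi]=1.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By compactness, it suffices to prove that one alternative holds, with uniform bounds, near each $A\in\cK$. If $\nabla Q(A)$ is invertible, take $Y=-({}^t\nabla Q)^{-1}$.

Assume that $\nabla Q(A)$ is singular. We claim that there are $b,\xi$ such that
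\begin{equation}\label{eq:claim}
\nabla Q(A)\xi\ne0,\qquad\langle b,\nabla Q(A)\xi\rangle=0,\qquad D^2Q(A)[b\otimes\xi,b\otimes\xi]<0.
\end{equation}
This implies (II) at all $A'$ near $A$. Indeed, normalize $\xi$, set $p=\nabla Q(A')\xi$ and $c=p/|p|^2$, and replace $b$ with a suitable multiple of its projection on $p^\perp$.

By the invariance of $Q$, we may assume in proving \eqref{eq:claim} that $A$ is diagonal with positive entries and that the minimum defining $Q(A)$ is attained at $s=1$. Write $D:=A^2-\Id=\operatorname{diag}(d_i)$, so that $d_i>-1$, and set $W(A'):=\tr[({}^t\!A'A'-\Id)^4]$. We have $Q\le W$, with equality at $A$. Hence
\[
\nabla Q(A)=\nabla W(A)=8AD^3,\qquad D^2Q(A)\le D^2W(A).
\]
In particular some $d_i$ vanishes. Minimality at $s=1$ gives $\sum(1+d_i)d_i^3=0$, and $D\neq0$. So $n\ge3$ and, after reordering, $d_1>0=d_2>d_3$. Choose non-zero numbers $p_1,p_3$ with
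\begin{equation}\label{eq:p}
\sum_{i=1,3}d_i^3\,(1+d_i/2)\,p_i^2=0 .
\end{equation}
For small $\theta>0$, set
\[
\xi:=e_2+\theta\sum_{i=1,3}p_ie_i,\qquad\gamma:=e_2-\theta\sum_{i=1,3}(1+d_i/2)p_ie_i,\qquad b:=A^{-1}\gamma .
\]
Clearly $AD^3\xi\ne0$, and $\langle b,AD^3\xi\rangle=\sum d_i^3\gamma_i\xi_i=0$ by \eqref{eq:p}. With $S:=\gamma\otimes\xi+\xi\otimes\gamma$ we have
\[
W(A+tb\otimes\xi)=\tr\big[(D+tS+t^2|b|^2\xi\otimes\xi)^4\big],
\]
and the coefficient of $t^2$ in this polynomial is
\[
4|b|^2\sum_id_i^3\xi_i^2+2\sum_{i,j}(d_i^2+d_id_j+d_j^2)S_{ij}^2 .
\]
Here $|b|^2=1+O(\theta^2)$, and the factor in front of $S_{22}^2$ vanishes. For $i=1,3$ we have $S_{2i}=S_{i2}=-\theta d_ip_i/2$. All other entries of $S$ are $O(\theta^2)$. By \eqref{eq:p}, the coefficient equals
\[
\theta^2\sum_{i=1,3}(4d_i^3+d_i^4)p_i^2+O(\theta^4)=-\theta^2\sum_{i=1,3}d_i^4p_i^2+O(\theta^4),
\]
where the error terms may depend on $A,p_1,p_3$. It is negative for small $\theta$, which proves \eqref{eq:claim}.
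\end{proof}

\section{Parametrization of chord-arc spaces}

In this section we state our key result and deduce Theorem \ref{th:transf} from it. We then prove it, and conclude with Theorems \ref{th:main} and \ref{th:surfaces}.

\subsection{Conformal Transformation Theorem}
We keep $q\in(0,1/16)$ fixed.

\begin{D}
A map $F$ is \emph{$\tau$-regular on $B_r(x)$ with linear part $A$} if $A\ne0$, $Q(A)\le q$ and
\[
|F-F(x)-Au_{x,r}|\le\tau\|A\|r\quad\text{on }B_r(x).
\]
A \emph{scale function} is a bounded $\frac1{100}$-Lipschitz function $\rho:X\to[0,\infty)$.
\end{D}

\begin{lemma}\label{lem:compare}
Let $\delta\le\tau\le\tau_0(n)$. Let $F$ be $\tau$-regular on $B_r(x)$ and on $B_{r'}(x')$, with linear parts $A$ and $A'$. Assume that $B_{r/2}(x)\subset B_{r'}(x')$ and $r'\le2r$. Then there is a rigid motion $R$, with differential $O$, such that
\[
|u_{x',r'}-R\circ u_{x,r}|\le C\delta r\ \text{ on }B_{r/2}(x),\qquad\|A'O-A\|\le C\tau\|A\|.
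\]
In particular $\|A'\|=(1+O(\tau))\|A\|$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:rigid} on $B_{r/2}(x)$ gives $R$. Comparing the two approximations of $F-F(x)$ on this ball, we get
\[
|(A'O-A)u_{x,r}|\le C\tau(\|A\|+\|A'\|)r .
\]
The density statement of Lemma \ref{lem:rigid} yields $\|A'O-A\|\le C\tau(\|A\|+\|A'\|)$. For small $\tau$ this implies $\|A'\|\le2\|A\|$, and the result follows.
\end{proof}

The key point of the next proposition is that iii) restores the assumption at the new scale with the same constants $q$ and $t^3$.

\begin{prop}\label{prop:key}
There is $t_0=t_0(n,q)>0$ such that the following holds for $t\in(0,t_0]$ and $\delta\le\delta_0(n,q,t)$. Let $Z\subset X$, let $\rho$ be a scale function, and set $\Omega:=Z\cap\{\rho>0\}$. Assume that for every $x\in\Omega$ the map $F:X\to\R^n$ is $t^3$-regular on $B_{\rho(x)}(x)$, with a linear part of norm $a(x)$.

Then there are a scale function $\rho'\le\rho/100$ and a map $F':X\to\R^n$, equal to $F$ on $\{\rho=0\}$, such that for every $x\in\Omega$:
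\begin{enumerate}[i)]
\item $|F'(x)-F(x)|\le Ct\,a(x)\rho(x)$;
\item if $\rho'(x)<50s\le\rho(x)$, then $F'$ is $Ct$-regular on $B_s(x)$, with a linear part of norm at least $a(x)/2$;
\item if $\rho'(x)>0$, then $F'$ is $t^3$-regular on $B_{\rho'(x)}(x)$, with a linear part of norm at most $2a(x)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:transf} given Proposition \ref{prop:key}]
We may assume $\eta\le1/100$. Take $q=(\eta/10)^4$, then $t$ small depending on $n$ and $q$, and then $\delta$ small.

Fix $o\in X$ and $R>0$. Set $Z=B_{2R}(o)$, $\rho_0\equiv50R$ and $F_0=u_{o,100R}$. By Lemma \ref{lem:rigid}, $F_0$ is $t^3$-regular on $B_{50R}(x)$ for all $x\in Z$, with an orthogonal linear part. Iterating Proposition \ref{prop:key}, we get maps $F_m$, scale functions $\rho_m$ and norms $a_m$. We put $a_m=0$ where $\rho_m=0$. On $Z$ we have $a_{m+1}\le2a_m$ and $\rho_{m+1}\le\rho_m/100$. By i), the maps $F_m$ converge on $Z$ to a map $F$ with
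\begin{equation}\label{eq:tail}
|F-F_m|\le Ct\,a_m\rho_m .
\end{equation}

Let $x\in B_R(o)$ and $s\in(0,R]$. Choose $m$ with $\rho_{m+1}(x)<50s\le\rho_m(x)$. For $y\in B_s(x)$ we have $\rho_{m+1}(y)\le51s$. Lemma \ref{lem:compare} gives $a_{m+1}(y)\le2a_m(y)\le4a_m(x)$. By \eqref{eq:tail}, $|F-F_{m+1}|\le Ct\,a_m(x)s$ on $B_s(x)$. Together with ii), this shows that $F$ is $Ct$-regular on $B_s(x)$. By \eqref{eq:sv}, there is $\alpha(x,s)>0$ such that $\alpha(x,s)^{-1}F$ is a $(3q^{1/4}+Ct+C\delta)$-isometry on $B_s(x)$. For small $t$ and $\delta$, it is an $\eta$-isometry.

It remains to let $R\to\infty$. Consider two of the above balls with $B_s(y)\subset B_r(x)$ and $r/4\le s\le r$. Testing on two points of $B_s(y)$ at distance at least $s/2$, we find
\begin{equation}\label{eq:alpha}
(1+20\eta)^{-1}\le\frac{\alpha(y,s)}{\alpha(x,r)}\le1+20\eta .
\end{equation}
For each integer $R\geq1$, translate and dilate $F$ so that $F(o)=0$ and $\alpha(o,1)=1$. By \eqref{eq:alpha}, for fixed $x$ and $r$ the quantities $\alpha(x,r)^{\pm1}$ and $|F(x)|$ stay bounded as $R\to\infty$. Their pointwise limits along a free ultrafilter have the required property.
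\end{proof}

\subsection{Proof of the key result}
We now prove Proposition \ref{prop:key}. No constant $C$ below depends on $t$ or $\delta$. We take $t$ small, and then $\delta$ so small that each quantity $\Psi$ which occurs is below any prescribed power of $t$.

\medskip
\noindent\textbf{Step 1.} We cover $\Omega$. Choose a maximal family $\{x_j\}\subset\Omega$ such that $\dist(x_j,x_k)\ge(r_j+r_k)/100$ for $j\ne k$, where $r_j:=\rho(x_j)$. Set
\[
B_j:=B_{r_j}(x_j),\qquad u_j:=u_{x_j,r_j},\qquad a_j:=a(x_j).
\]
Write the linear part of $F$ on $B_j$ as $a_jA_j$, so that $\|A_j\|=1$ and $Q(A_j)\le q$.

The balls $\frac1{100}B_j$ are disjoint, and $r_j/2\le r_k\le2r_j$ whenever $B_j$ meets $B_k$. By \eqref{eq:V} and \eqref{eq:lower}, each $B_j$ meets at most $J=J(n)$ balls $B_k$, itself included.

Write $j\sim k$ if $\frac15B_j$ meets $\frac15B_k$. In this case $r_j/r_k\le1.01$ and $\frac12B_k\subset B_j$. Lemma \ref{lem:compare} gives a rigid motion $R_{jk}$, with differential $O_{jk}$, such that
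\begin{equation}\label{eq:trans}
|u_j-R_{jk}\circ u_k|\le C\delta r_k\ \text{ on }\tfrac12B_k,\qquad A_jO_{jk}=A_k+O(t^3),\qquad\frac{a_j}{a_k}=1+O(t^3).
\end{equation}
We take $R_{kk}=\Id$.

For $x\in\Omega$, set $N(x):=\{j:x\in\frac15B_j\}$. By maximality there is $k=k(x)$ with $x\in\frac1{40}B_k$. By Lemma \ref{lem:compare}, $a_k=(1+O(t^3))a(x)$. The Lipschitz bound on $\rho$ gives
\begin{equation}\label{eq:incl}
\begin{gathered}
B_{\rho(x)/50}(x)\subset\tfrac1{10}B_k\cap\bigcap_{j\in N(x)}\tfrac12B_j,\\
B_{\rho(x)/50}(x)\cap\tfrac16B_j=\emptyset\quad\text{for }j\notin N(x).
\end{gathered}
\end{equation}
Applying \eqref{eq:trans} and the density statement of Lemma \ref{lem:rigid} on this ball, we get
\begin{equation}\label{eq:cocycle}
O_{ij}O_{jk}=O_{ik}+O(\delta)\qquad\text{for }i,j\in N(x).
\end{equation}

\medskip
\noindent\textbf{Step 2.} We define $\rho'$. For $j\sim k$, the three maps
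\[
u_j,\qquad u_k,\qquad\tfrac12(u_j+R_{jk}\circ u_k)
\]
are $C\delta$-splittings of $\frac12B_k$. Let $\zeta=\Psi$ be the corresponding constant of Proposition \ref{prop:propagation}. Call a ball \emph{bad} if, for some $j\sim k$, it is contained in $\frac12B_k$ and one of these three maps is not a $\zeta$-splitting of it. Set
\[
\rho'(x):=\sup\Big\{\Big(50s-\frac{\dist(x,y)}{100}\Big)_+:B_s(y)\text{ is bad}\Big\},
\]
with $\sup\emptyset=0$. By Proposition \ref{prop:propagation}, a bad ball satisfies $s\le\zeta^{1/n}r_k/2\le\zeta^{1/n}\rho(y)$. It follows that $\rho'$ is a scale function and that
\begin{equation}\label{eq:rho}
\rho'\le50\zeta^{1/n}\rho\le\rho/100 .
\end{equation}

Let $x\in\Omega$, $k=k(x)$ and $\rho'(x)<50s\le\rho(x)$. Then $B_s(x)$ is not bad. So $w:=u_k-u_k(x)$ is a $\zeta$-isometry on $B_s(x)$. For $j\in N(x)$ and $y\in B_s(x)$, the vectors $u_j(y)-u_j(x)$ and $O_{jk}w(y)$ and their half-sum all have length within $\zeta s$ of $\dist(x,y)$. The parallelogram identity and Lemma \ref{lem:rigid} give
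\begin{equation}\label{eq:good}
|u_j-u_j(x)-O_{jk}w|\le\Psi s,\qquad|w-O_su_{x,s}|\le\Psi s\qquad\text{on }B_s(x),
\end{equation}
for some $O_s\in\mathrm O(n)$.

Next we consider the open sets
\[
U_j:=\bigcup\Big\{\bB_{t^{-4}\rho'(x)/r_j}\big(u_j(x)/r_j\big):x\in\tfrac15B_j,\ \rho'(x)>0\Big\}.
\]
By \eqref{eq:rho}, $U_j\subset\bB_{1/2}$. We claim that
\begin{equation}\label{eq:small}
|U_j|\le Ct^{-4n}\zeta .
\end{equation}
For each $x$ in the definition of $U_j$, there is a bad ball $B_s(y)$ with $\rho'(x)\le100s$ and $\dist(x,y)\le5000s$. From $s\le\zeta^{1/n}(\rho(x)+50s)$ we get $s\le2\zeta^{1/n}\rho(x)$, so $y\in B_j$. Hence the badness of all these balls is due to at most $J^2$ pairs of indices. By the Vitali covering lemma, there is a disjoint subfamily $\{B_{s_i}(y_i)\}$ such that each $B_s(y)$ meets some $B_{s_i}(y_i)$ with $s_i\ge s/2$. Proposition \ref{prop:propagation} gives $\sum s_i^n\le C\zeta r_j^n$. Since $u_j$ is $\sqrt n$-Lipschitz, $U_j$ is covered by the balls of center $u_j(y_i)/r_j$ and radius $Ct^{-4}s_i/r_j$. This proves \eqref{eq:small}.

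\medskip
\noindent\textbf{Step 3.} We define $F'$. Fix a smooth function $\chi:\R^n\to[0,1]$, equal to $1$ on $\bB_{1/8}$ and supported in $\bB_{1/7}$. Set $\chi_j:=\chi(u_j/r_j)$ on $B_j$ and $\chi_j:=0$ elsewhere. Then $\chi_j=1$ on $\frac1{10}B_j$ and $\chi_j=0$ outside $\frac16B_j$. On $V:=\bigcup\frac1{10}B_j$, set $\theta_j:=\chi_j/\sum_i\chi_i$.

Say that $j$ has type $0$ if $Q(A_j)<q/2$. Otherwise $A_j\in\cK$, and we assign to $j$ one type, I or II, for which the corresponding alternative of Proposition \ref{prop:alg} holds.

If $j$ has type I, we have a matrix $Y_j$. By \eqref{eq:small}, Proposition \ref{prop:div} applies to $U_j$ with
\[
\sigma:=\big(2J\|\nabla\chi\|_\infty\big)^{-1}
\]
and gives a vector field $v_j$. Note that $\sigma$ and $\Lambda$ depend only on $n$.

If $j$ has type II, we have vectors $\xi_j,b_j,c_j$. Choose colors $\nu(j)\in\{1,\dots,J\}$ such that $\nu(i)\ne\nu(j)$ whenever $i\sim j$ and $i\ne j$. Set
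\[
\lambda_j:=t^{-2\nu(j)},\qquad\varphi_j:=\lambda_j\langle\xi_j,u_j\rangle/r_j .
\]
For indices of type II, write $i\prec j$ if $i\sim j$ and $\nu(i)<\nu(j)$. Write $i\preceq j$ if $i\prec j$ or $i=j$. Define the bounded constants
\[
m_{jj}:=-1,\qquad m_{ij}:=D^2Q(A_j)\big[(b_i\otimes\xi_i)O_{ij},\,b_j\otimes\xi_j\big]\quad\text{for }i\prec j .
\]

We set $F':=F$ outside $V$, and in particular on $\{\rho=0\}$. On $V$ we set
\begin{equation}\label{eq:F'}
\begin{split}
F':={}&\sum_j\theta_j\big(F(x_j)+a_jA_ju_j\big)+t^2\sum_{j\in\tI}a_jr_j\chi_j\,Y_jv_j(u_j/r_j)\\
&+\sum_{j\in\tII}\frac{a_jr_j}{\lambda_j}\chi_j\sin\varphi_j\,\Big(t\,b_j-t^2\sum_{i\preceq j}m_{ij}\chi_i\cos\varphi_i\ c_j\Big).
\end{split}
\end{equation}

\medskip
\noindent\textbf{Step 4.} We compare $F'$ with a Euclidean map and prove i) and ii). Fix $x\in\Omega$ and $k=k(x)$. From now on all sums run over $N(x)$. By \eqref{eq:incl}, no other index contributes to \eqref{eq:F'} on $B_{\rho(x)/50}(x)$. Regularity of $F$ on $B_j$ gives
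\begin{equation}\label{eq:value}
|F(x_j)+a_jA_ju_j(x)-F(x)|\le t^3a_jr_j\qquad\text{for }j\in N(x).
\end{equation}
Together with \eqref{eq:F'}, this proves i).

Regard the right-hand side of \eqref{eq:F'} as a function $G$ of independent variables $u_j\in\bB_{\rho(x)/40}(u_j(x))$, $j\in N(x)$. On this domain $\chi_k=1$. By \eqref{eq:value}, and because $\lambda_i\le\lambda_j$ for $i\preceq j$, the function $G$ is $Ca_k$-Lipschitz. Define
\[
g(z):=G\big((u_j(x)+O_{jk}z)_{j\in N(x)}\big),\qquad z\in\bB_{\rho(x)/40}.
\]
Then $g(0)=F'(x)$. If $\rho'(x)<50s\le\rho(x)$, we deduce from \eqref{eq:good} that
\begin{equation}\label{eq:model}
|F'-g\circ(O_su_{x,s})|\le C\Psi a_ks\quad\text{on }B_s(x).
\end{equation}

Let us differentiate $g$. We keep the symbols $\chi_j,\theta_j,\varphi_j$ for the corresponding functions of $z$. Let $\ell_j(z):=F(x_j)+a_jA_j(u_j(x)+O_{jk}z)$. By \eqref{eq:trans} and \eqref{eq:value},
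\[
|\ell_j-\ell_k|+r_k\|d\ell_j-d\ell_k\|\le Ct^3a_kr_k .
\]
So the first sum, which equals $\ell_k+\sum\theta_j(\ell_j-\ell_k)$, has differential $a_k(A_k+O(t^3))$. In the last sum, derivatives falling on a cut-off function contribute $O(a_kt/\lambda_j)=O(a_kt^3)$. Those falling on $\cos\varphi_i$ with $i\prec j$ contribute $O(a_kt^2\lambda_i/\lambda_j)=O(a_kt^4)$. Therefore, almost everywhere,
\begin{equation}\label{eq:dg}
\frac{dg}{a_k}=A_k+t\sum_{j\in\tII}\chi_j\cos\varphi_j\,E_j-t^2\sum_{j\in\tII}h_jE_j'+t^2\sum_{j\in\tI}Y_j\,d(\chi v_j)\,O_{jk}+O(t^3).
\end{equation}
Here $d(\chi v_j)$ is evaluated at $(u_j(x)+O_{jk}z)/r_j$, and
\begin{gather*}
E_j:=(b_j\otimes\xi_j)O_{jk},\qquad E_j':=(c_j\otimes\xi_j)O_{jk},\\
h_j:=-\chi_j^2\cos2\varphi_j+\sum_{i\prec j}m_{ij}\chi_i\chi_j\cos\varphi_i\cos\varphi_j .
\end{gather*}
In particular $\|dg-a_kA_k\|\le Cta_k$. With \eqref{eq:model}, this proves ii), the linear part being $a_kA_kO_s$.

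\medskip
\noindent\textbf{Step 5.} We prove iii). Assume that $s:=\rho'(x)>0$. By \eqref{eq:rho}, estimate \eqref{eq:model} applies to this radius.

For $j\in N(x)$, the set $U_j$ contains the ball of center $u_j(x)/r_j$ and radius $t^{-4}s/r_j$. Hence $g$ is smooth on $\bB_{2s}$, formula \eqref{eq:dg} holds at $z=0$, and Proposition \ref{prop:div} gives
\[
|\nabla^2g|\le Ca_k\Big(\frac{t^{-2J}}{r_k}+\frac{t^4}{s}\Big)\quad\text{on }\bB_{2s}.
\]
Since $s\le\Psi r_k$, Taylor's formula and \eqref{eq:model} yield
\[
|F'-F'(x)-dg(0)O_su_{x,s}|\le C\big(t^4+t^{-2J}\Psi\big)a_ks\le\tfrac12t^3a_ks\quad\text{on }B_s(x).
\]
Moreover $\|dg(0)\|=(1+O(t))a_k$. It only remains to show that $Q(dg(0))\le q$.

If $k$ has type $0$, then $Q(dg(0))\le q/2+Ct\le q$.

Otherwise $A_k\in\cK$, and we expand $Q$ at $A_k$ to second order. By \eqref{eq:trans}, $A_k=A_jO_{jk}+O(t^3)$. We use the right $\mathrm O(n)$-invariance of $Q$, Proposition \ref{prop:alg} and \eqref{eq:cocycle}. Up to errors $O(t^3)$, they give
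\begin{gather*}
DQ(A_k)[E_j]=0,\qquad DQ(A_k)[E_j']=1,\\
DQ(A_k)[Y_j\,d(\chi v_j)\,O_{jk}]=-\Div(\chi v_j),\\
D^2Q(A_k)[E_j,E_j]=-4,\qquad D^2Q(A_k)[E_i,E_j]=m_{ij}\quad\text{for }i\prec j.
\end{gather*}
Any two distinct indices of type II in $N(x)$ are comparable for $\prec$. So, up to $O(t^3)$, the quadratic term of the expansion is
\[
t^2\sum_{j\in\tII}\Big(-2\chi_j^2\cos^2\varphi_j+\sum_{i\prec j}m_{ij}\chi_i\chi_j\cos\varphi_i\cos\varphi_j\Big)=t^2\sum_{j\in\tII}(h_j-\chi_j^2).
\]
The terms $h_j$ cancel against the linear term, and we are left with
\[
Q(dg(0))=Q(A_k)-t^2\sum_{j\in\tII}\chi_j(x)^2-t^2\sum_{j\in\tI}\Div(\chi v_j)\big(u_j(x)/r_j\big)+O(t^3).
\]
Since $u_j(x)/r_j\in U_j$, at this point we have
\[
\Div(\chi v_j)\ge\chi_j(x)-\sigma\|\nabla\chi\|_\infty=\chi_j(x)-\frac1{2J}.
\]
The set $N(x)$ has at most $J$ elements, $\chi_k(x)=1$, and $k$ has type I or II. We conclude that
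\[
Q(dg(0))\le q-t^2+\tfrac12t^2+Ct^3\le q .
\]
This proves iii) and completes the proof of Proposition \ref{prop:key}.\qed

\subsection{Quasisymmetry}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $F$ be given by Theorem \ref{th:transf}, with $\eta\le1/100$ small depending on $n$ and $\eps$. For $x\ne y$,
\[
1-2\eta\le\frac{|F(x)-F(y)|}{\alpha(x,2\dist(x,y))\,\dist(x,y)}\le1+2\eta .
\]
In particular $F$ is injective. Let $y,z\ne x$ and $\lambda=\dist(x,y)/\dist(x,z)$. Iterating \eqref{eq:alpha}, we get
\[
\frac{|F(x)-F(y)|}{|F(x)-F(z)|}\le\frac{1+2\eta}{1-2\eta}\,(1+20\eta)^{1+|\log_2\lambda|}\,\lambda\le H_{\eps/3}(\lambda)
\]
for $\eta$ small enough. So $F$ is $H_{\eps/3}$-quasisymmetric, hence continuous.

By Lemma \ref{lem:onto}, $F(B_r(x))$ contains the ball of center $F(x)$ and radius $r\alpha(x,r)/2$. By \eqref{eq:alpha}, this radius tends to infinity with $r$. Thus $F$ is onto. Its inverse $f$ is quasisymmetric with control function
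\[
\lambda\mapsto1/H_{\eps/3}^{-1}(1/\lambda)\le H_\eps(\lambda).\qedhere
\]
\end{proof}

\begin{rem}
For fixed $o$ and $R$, the construction uses \eqref{eq:R} and \eqref{eq:V} only for $x\in B_{100R}(o)$ and $r\le100R$. If a complete metric space satisfies them in this range, the same proof shows that $B_{R/4}(o)$ is $H_\eps$-quasisymmetrically equivalent to an open subset of $\R^n$.
\end{rem}

For Theorem \ref{th:surfaces} we use the extension theorem of Tukia and V\"ais\"al\"a \cite{TV}, which reads as follows. Given $n<N$ and $K>1$, there is $s>0$ such that every $H$-quasisymmetric embedding of $\R^n$ into $\R^N$, with $|H(\lambda)-\lambda|\le s$ for $0\le\lambda\le1/s$, extends to a $K$-quasiconformal homeomorphism of $\R^N$.

\begin{proof}[Proof of Theorem \ref{th:surfaces}]
By \eqref{eq:CA}, the set $\Sigma$ with the restricted Euclidean distance is a $\delta$-chord-arc space. Let $s$ correspond to $K=1+\eps$ in the extension theorem. Choose $\eps'\le\eps$ so that $|H_{\eps'}(\lambda)-\lambda|\le s$ on $[0,1/s]$. For $\delta$ small, Theorem \ref{th:main} gives an $H_{\eps'}$-quasisymmetric homeomorphism $f:\R^n\to\Sigma$, and the extension theorem applies to it.
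\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:onto}}

We may assume that $r=1$, that $u(x)=0$, and that $h:=\eps+\delta$ is small. We construct a continuous approximate inverse of $u$ by dyadic subdivision.

Let $L=L(n)$ be large, and let $K$ be the union of the closed cubes of the grid $h\mathbb Z^n$ which meet $\overline\bB_{1-Lh}$. By Lemma \ref{lem:rigid}, for each vertex $z$ of these cubes there is $\psi(z)\in B_1(x)$ with $|u(\psi(z))-z|\le Ch$. The vertices of each cube are sent to a set of diameter at most $d_0:=Ch$.

Set $d_m:=(1-2^{-n-1})^md_0$. Assume that $\psi$ is defined on the vertices of the $m$-th dyadic subdivision of $K$, and sends the vertices of each of its cubes to a set of diameter at most $d_m$. Each new vertex $z$ of the next subdivision is the center of a unique face of positive dimension of the $m$-th one. Choose a vertex $z'$ of this face and a chart $\phi$ of $B_{10d_m}(\psi(z'))$. Let $\psi(z)$ be a point whose image under $\phi$ is within $C\delta d_m$ of the average of $\phi\circ\psi$ over the vertices of the face. Then $\dist(\psi(z),\psi(z'))\le2d_m$.

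Consider a cube of the $m$-th subdivision and one of its vertices $z_0$. All old and new vertices in this cube are sent into $B_{4d_m}(\psi(z_0))$. This ball is contained in each of the balls used for the faces of the cube. By Lemma \ref{lem:rigid}, the averaging relations also hold, up to $C\delta d_m$, in a chart $\phi_0$ of $B_{4d_m}(\psi(z_0))$.

Let $\Gamma$ be the convex hull of the images of the old vertices under $\phi_0\circ\psi$. It contains $\phi_0(\psi(z_0))=0$. The vertices of the subcube at $z_0$ are the centers of the faces containing $z_0$, and the corresponding averages lie in $(1-2^{-n})\Gamma$. So these vertices are sent to a set of diameter at most $(1-2^{-n}+C\delta)d_m\le d_{m+1}$. This completes the induction.

Summing a geometric series, we see that $\psi$ sends the dyadic points of any cube of the $m$-th subdivision to a set of diameter at most $Cd_m$. Since $X$ is complete, $\psi$ extends continuously to $K$. The constants $C$ do not depend on $L$, so for $L$ large we have $\dist(\psi(z),x)\le1-Lh+Ch<1$ on $K$. Moreover $|u(\psi(z))-z|\le Ch$ on $K$.

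Finally, if $|p|\le1-Lh-Ch$, the map $z\mapsto p+z-u(\psi(z))$ sends $\overline\bB_{1-Lh}$ into itself. By Brouwer's theorem it has a fixed point $z$, and then $p=u(\psi(z))$.\qed

\end{document}
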